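\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{prg}[thm]{}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\KK}{KK}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\inter}{int}

\begin{document}
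\title[The range of the Elliott invariant]{The range of the Elliott invariant for nuclear $C^*$-algebras of stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every countable simple ordered abelian group, however perforated, is the ordered $\K_0$-group of a unital, simple, separable, nuclear $C^*$-algebra of stable rank one. The $\K_1$-group, the trace simplex and its pairing with $\K_0$ can be prescribed at the same time. This removes weak unperforation from Elliott's range theorem and determines the range of the Elliott invariant on all unital, simple, separable, nuclear, stably finite $C^*$-algebras. It also determines the possible compact parts of the unitary Cuntz semigroup for those of stable rank one. The main tool is a Hahn--Banach theorem whose scalars are differences of Cuntz classes.
\end{abstract}
\maketitle

\section{Introduction}

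Two questions are attached to any invariant: which algebras it distinguishes, and which values it takes. For a unital, simple, separable, nuclear, stably finite $C^*$-algebra $B$, the Elliott invariant is
\[
\Ell(B)=(\K_0(B),\K_0(B)^+,[1_B],\K_1(B),T(B),r_B).
\]
The groups are countable, $\K_0(B)$ is a simple ordered group, and $T(B)$ is a metrizable Choquet simplex. By \cite{BR92} and \cite{H14}, the map $r_B$ from $T(B)$ to the state space of $\K_0(B)$ is onto. Elliott showed in \cite{E96} that all such data occur, provided that the ordered group is \emph{weakly unperforated}: $ng>0$ for some $n\geq 1$ implies $g>0$. This is exactly the range of the invariant on $\cZ$-stable algebras (see \cite{GJS00}).

Weak unperforation is not automatic. Villadsen found the first simple counterexample in \cite{V98}, and it is nuclear and has stable rank one. Elliott and Villadsen then realized $\Z$ with positive cone $\{0,2,3,\dots\}$ in \cite{EV00}, and Toms realized a larger family of cones in $\Z$ in \cite{T03}. These constructions obtain the desired order from Euler classes of specially chosen vector bundles. To our knowledge, the range has remained unknown even when $\K_0=\Z$.

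The same question arises for the finer invariants meant to go beyond $\cZ$-stability. For $C^*$-algebras of stable rank one, Cantier \cite{C21} combined the Cuntz semigroup with $\K_1$ into the unitary Cuntz semigroup $\Cu_1$. In the unital simple case, its compact elements encode the ordered $\K$-theory. Little is known about its values on nuclear algebras with perforation; even the Cuntz semigroups of Villadsen's algebras have not been computed (see \cite{CT26}).

We show that neither nuclearity nor stable rank one restricts the Elliott invariant.

\begin{thm}\label{thm:main}
Let $(G,G^+,u)$ be a countable simple ordered abelian group with order unit $u\neq0$, let $G'$ be a countable abelian group, let $\Delta$ be a metrizable Choquet simplex, and let $r$ be a continuous affine map from $\Delta$ onto the state space of $(G,G^+,u)$. Then there is a unital, simple, separable, nuclear $C^*$-algebra $B$ of stable rank one, satisfying the UCT, such that
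\[
\Ell(B)\simeq(G,G^+,u,G',\Delta,r).
\]
\end{thm}

The proof uses Euler classes only once, to build a single algebra $A$ that does not depend on $G$. The order of $G$ is then copied into the Cuntz semigroup of $A$ by the following result. Call $x\in\Cu(A)$ \emph{continuous} if $x\ll x+e$ for all $e\neq0$, and let $\Gamma(A)$ be the ordered Grothendieck group of the continuous elements.

\begin{thm}\label{thm:HB}
Let $A$ be a separable, simple, stably projectionless $C^*$-algebra of stable rank one. Let $L$ be a subgroup of an abelian group $Y$, let $f\colon L\to\Gamma(A)$ be a group morphism, and let $y_1,\dots,y_d\in Y$ and $b_1,\dots,b_d\in\Gamma(A)$. The following are equivalent:

(i) $f$ extends to a group morphism $F\colon Y\to\Gamma(A)$ with $F(y_i)<b_i$ for all $i$.

(ii) $f(\sum_i n_iy_i)<\sum_i n_ib_i$ for every nonzero $(n_i)\in\N^d$ with $\sum_i n_iy_i\in L$.
\end{thm}

Thus $\Gamma(A)$ has the extension property of the real numbers, although it may have torsion and perforation.

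The algebra $B$ is an inductive limit of extensions of $\cZ$-stable algebras $C_n$ by hereditary subalgebras of $A\otimes\cK$. The group $\K_0(C_n)$ is a finitely generated subgroup of $G$, and only finitely many of its positive elements lie outside $G^+$. Theorem~\ref{thm:HB} lets us choose the extension so that the corresponding projections do not lift.

We do not control the non-compact part of $\Cu_1(B)$, and we do not decide whether $\Cu_1$ classifies these algebras. Nor do we know whether $B$ can always be chosen approximately subhomogeneous.

Section~2 collects the results we use. In Sections~3 and~4 we study $\Gamma(A)$ and prove Theorem~\ref{thm:HB}. The algebra $A$ is built in Section~5, and Theorem~\ref{thm:main} is proved in Section~6. Section~7 gives the consequences for $\Cu_1$.

\section{Preliminaries}

\subsection{Ordered groups}
We write $\N=\{0,1,2,\dots\}$. An ordered group is an abelian group $G$ with a submonoid $G^+$ such that $G=G^+-G^+$ and $G^+\cap-G^+=\{0\}$. We write $a<b$ if $b-a\in G^+\setminus\{0\}$. The group is \emph{simple} if every $a>0$ is an order unit. In that case every state is strictly positive on $G^+\setminus\{0\}$. Conversely, if all states are strictly positive at $g$, then $ng>0$ for some $n\geq1$; see \cite[Theorem 4.12]{G86}.

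\subsection{The Cuntz semigroup in stable rank one}
We use the axioms (O1)--(O4) and the continuity of the functor $\Cu$ freely; see \cite{CEI08}. Let $A$ be separable and of stable rank one. Then $\Cu(A)$ has the following properties; see \cite{CEI08}, \cite{RW10} and \cite[Sections 2 and 3]{APRT22}.

(C1) If $x'\ll x\leq y$, there is $z$ with $x'+z\leq y\leq x+z$.

(C2) (Weak cancellation.) If $x+z\ll y+z$, then $x\ll y$. If $x+z\leq y+z'$ and $z'\ll z$, then $x\leq y$.

(C3) Any two elements have an infimum, and $(x\wedge y)+z=(x+z)\wedge(y+z)$.

(C4) The elements of $\Cu(A)$ are the isomorphism classes of countably generated Hilbert $A$-modules, with addition given by direct sum. The compact elements are the classes of projections.

\subsection{Existence and uniqueness theorems}
We call a $C^*$-algebra \emph{classifiable} if it is unital, simple, separable, nuclear, $\cZ$-stable, has a tracial state and satisfies the UCT. Such an algebra has stable rank one, and any element of its $\K_0$-group which is strictly positive on all tracial states is the class of a projection; see \cite{R04}.

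\begin{prg}\label{prg:range}\textbf{(Elliott's range theorem.)}
Let $G,G'$ be countable abelian groups, let $u\in G$, let $T$ be a nonempty metrizable Choquet simplex and let $\rho\colon G\to\Aff(T)$ be a group morphism with $\rho(u)=1$. Then there is a classifiable algebra with $(\K_0,[1])=(G,u)$, $\K_1=G'$, trace simplex $T$ and pairing $\rho$. See \cite{E96} and \cite{GLN20}.
\end{prg}

\begin{prg}\label{prg:finite}\textbf{(Embeddings into classifiable algebras.)}
Let $D$ be a unital, separable, nuclear $C^*$-algebra satisfying the UCT and let $C$ be classifiable. Let $\alpha_*\colon\K_*(D)\to\K_*(C)$ be a graded group morphism preserving the class of the unit. Let $\sigma\colon T(C)\to T(D)$ be a continuous affine map whose values are faithful traces, and suppose that $t(\alpha_0(g))=\sigma(t)(g)$ for all $t\in T(C)$ and $g\in\K_0(D)$. Then some unital embedding $D\to C$ induces $\alpha_*$ and $\sigma$. See \cite[Corollary C]{CGSTW}.
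\end{prg}

\begin{prg}\label{prg:infinite}\textbf{(Embeddings into purely infinite algebras.)}
Let $D$ be as in \ref{prg:finite} and let $Q$ be unital, simple and purely infinite. Every element of $\KK(D,Q)$ that preserves the $\K_0$-class of the unit is induced by a unital embedding. Two unital embeddings with the same $\KK$-class are asymptotically unitarily equivalent. This is due to Kirchberg; see \cite[Theorems A and B, and Section 9]{Ga24}.
\end{prg}

\section{The group of continuous elements}

In this section, $A$ is a nonzero, separable, simple, stably projectionless $C^*$-algebra of stable rank one. We write $S:=\Cu(A)$, $S^*:=S\setminus\{0\}$, and $\infty$ for the largest element of $S$.

By (C4), the only compact element of $S$ is $0$. By simplicity, $\sup_n ne=\infty$ for all $e\in S^*$, and $S^*$ is downward directed. By Glimm's halving lemma, for $e\in S^*$ and $k\geq 1$ there is $f\in S^*$ with $kf\leq e$. Since $S$ is countably based, we may fix a sequence $(e_n)_n$ in $S^*$ such that $e_{n+1}\ll e_n$ and every element of $S^*$ dominates some $e_n$.

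\subsection{Density and divisibility}

\begin{lma}\label{lma:soft}
(i) If $x'\ll x\neq0$, then $x'+e\ll x$ for some $e\in S^*$.

(ii) If $x\leq y+e$ for all $e\in S^*$, then $x\leq y$.
\end{lma}

\begin{proof}
(i) Choose $x'\ll x_1\ll x_2\ll x$ and $z$ with $x_1+z\leq x\leq x_2+z$. Since $x$ is not compact, $z\neq0$. Take $0\neq e\ll z$.

(ii) Let $x'\ll x\neq 0$ and take $e$ as in (i). Then $x'+e\ll y+e$, so $x'\leq y$ by (C2).
\end{proof}

The next lemma plays the role of Zhang's approximate division of projections in real rank zero \cite{Z91}.

\begin{lma}\label{lma:chain}
Let $x'\ll x$ and $e\in S^*$. There are elements $y_N\ll\dots\ll y_1\ll e$ whose sum $s$ satisfies $s\ll x$, $s\ll s+e$ and $x'\ll s+e$.
\end{lma}

\begin{proof}
Choose $x'\ll x_0\ll x$, then $N\geq1$ with $x_0\leq Ne$, and then $x'\ll x_N\ll\dots\ll x_1\ll x_0$. Put $y_0:=e$ and $t_0:=0$. We construct $y_k\ll y_{k-1}$ and $t_k$ so that, with $s_k:=y_1+\dots+y_k$,
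\begin{equation}\label{eq:chain}
s_k\ll t_k\leq x,\qquad t_k\leq y_0+\dots+y_{k-1},\qquad x_k\leq s_k+e+(N-k)y_k.
\end{equation}
This holds for $k=0$. Note that the middle condition gives $t_k\leq s_k+e$.

Assume \eqref{eq:chain} for some $k<N$, and put $m:=N-k$. Choose $s_k\ll t\ll t_k$ and $z$ with $t+z\leq x\leq t_k+z$. Let $y:=y_k\wedge z$. By (C3),
\[
s_k+e+my=\bigwedge_{j=0}^m\big(s_k+e+jz+(m-j)y_k\big).
\]
The term $j=0$ dominates $x_k$, and the other terms dominate $t_k+z\geq x$. Hence $x_{k+1}\ll s_k+e+my$, and there is $y_{k+1}\ll y$ with $x_{k+1}\leq s_k+e+my_{k+1}$. Then \eqref{eq:chain} holds for $k+1$ with $t_{k+1}:=t+y$. Finally, take $s:=s_N$.
\end{proof}

\begin{dfn}
An element $x\in S$ is \emph{continuous} if $x\ll x+e$ for all $e\in S^*$. We write $\Gamma^+$ for the set of continuous elements.
\end{dfn}

\begin{prop}\label{prop:cont}
(i) If $x'\ll x$, there is $y\in\Gamma^+$ with $x'\ll y\ll x$.

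(ii) For $x,y\in S$, we have $x+y\in\Gamma^+$ if and only if $x,y\in\Gamma^+$.

(iii) If $x,y\in S$, $z\in\Gamma^+$ and $x+z\leq y+z$, then $x\leq y$.

(iv) Let $x,y\in\Gamma^+$ with $y\neq0$. Then $x\ll y$ if and only if $y=x+z$ for some nonzero $z\in\Gamma^+$.

(v) For $x\in\Gamma^+$ and $d\geq1$, there is $y\in\Gamma^+$ with $dy=x$.
\end{prop}

\begin{proof}
(i) We may assume $x\neq0$. Choose $0\neq e\leq e_1$ with $x'+e\ll x$, and apply Lemma~\ref{lma:chain} to $x'+e\ll x$. We get $s_1\ll x$ with $s_1\ll s_1+e$ and $x'+e\ll s_1+e$. Then $s_1\neq0$, and $x'\ll s_1$ by (C2). Choose $x'\ll s_1'\ll s_1$ with $s_1\ll s_1'+e_1$. Repeating this, we obtain
\[
s_n'\ll s_{n+1}'\ll s_{n+1}\ll s_n,\qquad s_n\ll s_n'+e_n.
\]
Then $y:=\sup_ns_n'$ satisfies $x'\ll y\ll x$ and $y\leq s_n\ll y+e_n$ for all $n$.

(ii) One implication is (C2). The other follows from (O3) and Glimm's lemma.

(iii) Let $x'\ll x\neq0$ and choose $e\in S^*$ with $x'+e\ll x$. Then $x'+e+z\ll x+z+e\leq y+z+e$, so $x'\leq y$ by (C2).

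(iv) If $y=x+z$ with $z\neq0$, then $x\ll y$ by continuity of $x$. Conversely, assume $x\ll y$ and put $x_n:=x+e_n$. By Lemma~\ref{lma:soft}, $x_n\leq y$ for large $n$. The same lemma gives $e'\gg e_{n+1}$ and $f\in S^*$ with $e'+f\leq e_n$, whence $x_{n+1}\ll(x+f)+e'\leq x_n$. For large $n$, use (C1) to choose $z_n$ with
\[
x_{2n+1}+z_n\leq y\leq x_{2n}+z_n.
\]
Since $x_{2n+1}+z_n\leq x_{2n+2}+z_{n+1}$, the sequence $(z_n)_n$ increases by (C2). Its supremum $z$ satisfies $x+z\leq y\leq x+z+e_n$ for all $n$, so $x+z=y$ by Lemma~\ref{lma:soft}. We have $z\in\Gamma^+$ by (ii), and $z\neq0$ because $y$ is not compact.

(v) Let $x\neq0$. We first show that, for each $e\in S^*$, we can write $x=dy+c$ with $y,c\in\Gamma^+$ and $0\neq c\leq e$. Choose $f\in S^*$ with $(d+2)f\leq e$, and $x'\ll x$ with $x\leq x'+f$. Apply Lemma~\ref{lma:chain} to $x'\ll x$ and $f$, and put $y_j:=0$ for $j>N$. By (i), there is $y\in\Gamma^+$ with
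\[
\sum_{j\geq1}y_{dj+1}\leq y\leq\sum_{j\geq1}y_{dj}.
\]
Since the $y_j$ decrease, $dy\leq s\leq df+dy$. As $s\ll x$, (iv) gives $x=dy+c$ with $0\neq c\in\Gamma^+$. Moreover $x\leq s+2f\leq dy+e$, so $c\leq e$ by (iii).

Iterating, write $c_0:=x$ and $c_{n-1}=da_n+c_n$ with $0\neq c_n\leq e_n$. Then $a:=\sum_na_n$ satisfies $da\leq x\leq da+e_n$ for all $n$. Thus $da=x$, and $a\in\Gamma^+$ by (ii).
\end{proof}

The monoid $\Gamma^+$ is cancellative, so it is the positive cone of an ordered group $\Gamma=\Gamma(A)$. For $x,y\in\Gamma^+$ with $y\neq0$, part (iv) says that $x<y$ in $\Gamma$ if and only if $x\ll y$ in $S$.

\begin{cor}\label{cor:riesz}
The ordered group $\Gamma$ is simple, and $\Gamma^+$ and $\Gamma$ are divisible. If finitely many elements of $\Gamma$ satisfy $a_i<b_j$ for all $i,j$, then there is $y\in\Gamma$ with $a_i<y<b_j$ for all $i,j$.
\end{cor}

\begin{proof}
Continuous elements are way below $\infty$, which gives simplicity. Divisibility is Proposition~\ref{prop:cont}(v). For the last claim, we may assume that both families are nonempty, as $\Gamma$ is directed. After a translation, all $a_i>0$. Choose $e\in S^*$ with $a_i+e\leq b_j$ in $S$ for all $i,j$, and let $w:=\bigwedge_jb_j$. Then $a_i\ll w$, so some $w'\ll w$ dominates every $a_i$. Take $y\in\Gamma^+$ with $w'\ll y\ll w$.
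\end{proof}

\subsection{Corona algebras}
For a countably generated Hilbert $A$-module $H$, we write $\pi\colon\cL(H)\to\cQ(H):=\cL(H)/\cK(H)$ for the quotient map. Recall that $\cK(H)$ is isomorphic to a $\sigma$-unital hereditary subalgebra of $A\otimes\cK$, with multiplier algebra $\cL(H)$. If $H\neq0$, it is simple and non-unital.

\begin{prop}\label{prop:corona}
Assume that $\K_*(A)=0$ and $0\neq[H]\in\Gamma^+$. Then $\cQ(H)$ is simple and purely infinite. Sending a projection $P\in M_k(\cL(H))$ to $[PH^k]$ induces isomorphisms
\[
\K_0(\cQ(H))\simeq\K_0(\cL(H))\simeq\Gamma.
\]
\end{prop}

\begin{proof}
Let $(h_n)_n$ be an approximate unit of $\cK(H)$ with $h_{n+1}h_n=h_n$, and let $e\in S^*$. By continuity, $[H]\ll[h_k]+e$ for some $k$. For $m>n>k$, the element $h_m-h_n$ is orthogonal to $h_k$. Hence $[h_m-h_n]+[h_k]\ll[h_k]+e$, and $[h_m-h_n]\leq e$ by (C2). This means that $\cK(H)$ has continuous scale, so its corona algebra is simple and purely infinite by \cite{L04}.

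By (C4) and Proposition~\ref{prop:cont}(ii), the assignment $P\mapsto[PH^k]$ embeds the Murray--von Neumann monoid of $\cL(H)$ into $\Gamma^+$. It is onto, because every element of $\Gamma^+$ is a summand of a multiple of $[H]$. Finally, $\K_0(\pi)$ is an isomorphism since $\K_*(\cK(H))=0$.
\end{proof}

We use these identifications from now on. The next lemma is a variant of the classification of extensions by algebras with continuous scale in \cite{LN23} and \cite{GLN23}. The last step of its proof is an argument of Phillips and Weaver \cite{PW07}.

\begin{lma}\label{lma:extend}
Retain the assumptions of Proposition~\ref{prop:corona}. Let $j\colon D\to C$ be a unital embedding between separable, nuclear $C^*$-algebras satisfying the UCT, with $\K_0(j)$ injective and $\K_1(j)$ bijective. Let $\varphi\colon D\to\cQ(H)$ be a unital embedding, and let $\beta\colon\K_0(C)\to\Gamma$ be a group morphism with $\beta\circ\K_0(j)=\K_0(\varphi)$. Then there is a unital embedding $\psi\colon C\to\cQ(H)$ with $\psi\circ j=\varphi$ and $\K_0(\psi)=\beta$.
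\end{lma}

\begin{proof}
Choose $\kappa\in\KK(C,\cQ(H))$ inducing $\beta$ and $\K_1(\varphi)\circ\K_1(j)^{-1}$. Then $[\varphi]-j^*\kappa$ lies in the $\Ext$-term of the UCT sequence of $D$. Since $\K_*(j)$ is injective, $j^*$ is onto between the $\Ext$-terms. We can therefore correct $\kappa$ so that $j^*\kappa=[\varphi]$. By \ref{prg:infinite}, $\kappa$ is the class of a unital embedding $\psi_0$, and $\psi_0\circ j$ is asymptotically unitarily equivalent to $\varphi$. It suffices to show that these two maps are unitarily equivalent.

Let $a_k,b_k\in\cL(H)$ be lifts of $\psi_0(j(d_k))$ and $\varphi(d_k)$, where $(d_k)_k$ is dense in $D$. Lifting the path of unitaries and sampling it, we get a bounded sequence $(x_n)_n$ in $\cL(H)$ such that $\pi(x_n)$ is unitary, $x_{n+1}-x_n\to0$, and $\pi(x_na_k-b_kx_n)\to0$ for each $k$. A quasicentral approximate unit provides positive elements $f_n\in\cK(H)$ with $\sum_nf_n^2=1$ strictly and $f_nf_m=0$ for $|n-m|\geq2$, such that for $n\geq2$ and $k\leq n+1$:
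\begin{align*}
\|[f_n,y]\|&\leq2^{-n}&&\text{for }y\in\{x_k,\,a_k,\,b_k\},\\
\|f_nyf_n\|&\leq\|\pi(y)\|+2^{-n}&&\text{for }y\in\{x_n^*x_n-1,\ x_nx_n^*-1,\ x_na_k-b_kx_n\}.
\end{align*}
Put $x:=\sum_nf_nx_nf_n$. Then $f_nx-x_nf_n\to0$ and $f_nx^*-x_n^*f_n\to0$. Hence each of $x^*x-1$, $xx^*-1$ and $xa_k-b_kx$ is congruent modulo $\cK(H)$ to a sum $\sum_nf_ny_nf_n$ whose terms tend to $0$. Such sums lie in $\cK(H)$, so $\pi(x)$ is the required unitary.
\end{proof}

\section{A Hahn--Banach theorem}

In this section we only use the properties of $\Gamma$ listed in Corollary~\ref{cor:riesz}. Let $L$ be a subgroup of $\Q^d$ and let $C\subseteq\R^d$ be a cone. A group morphism $f\colon L\to\Gamma$ is \emph{strictly positive on $C$} if $f(x)>0$ for all nonzero $x\in L\cap C$.

In the presence of perforation, the usual one-step extension fails when we adjoin an element with a multiple in $L$. We show that it survives in index two, and reduce to that case by dyadic approximation. The approximation is in the spirit of Gubeladze's treatment of divisible simplicial monoids \cite{Gu90}.

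\begin{prop}\label{prop:lattice}
Let $L$ be a subgroup of $\Z^d$. Every group morphism $f\colon L\to\Gamma$ that is strictly positive on $\R^d_+$ extends to a group morphism $\Z^d\to\Gamma$ that is strictly positive on $\R^d_+$.
\end{prop}

\begin{proof}
\emph{Step 1: we may assume that $L$ has finite index.} Let $w\in\Z^d$ be outside the rational span of $L$. The monoid $M:=(L+\Z w)\cap\N^d$ is graded by the coefficient of $w$. Its submonoids of nonnegative and of nonpositive degrees are finitely generated, by Gordan's lemma. Suppose that each has at most $k$ generators, and let $m\geq1$ be a common multiple of their nonzero degrees. An element of degree at least $km$ then has a summand of degree $m$, and similarly for negative degrees. So, with $N:=km$, every element of degree $\pm lN$, $l\geq1$, is a sum of $l$ elements of degree $\pm N$.

By Dickson's lemma, there are finitely many minimal elements $Nw-a_i$ of degree $N$ and $b_j-Nw$ of degree $-N$, where $a_i,b_j\in L$. Every element of degree $\pm N$ is the sum of one of these and an element of $L\cap\N^d$. Since $0\neq b_j-a_i\in\N^d$, we have $f(a_i)<f(b_j)$. Define $f(Nw)$ so that $f(a_i)<f(Nw)<f(b_j)$ for all $i,j$. This extends $f$ to $L+\Z Nw$, preserves strict positivity, and increases the rank of the domain.

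\emph{Step 2: enlarging the cone.} Write $|x|:=\sum_ix_i$. For rational $\varepsilon>0$, let
\[
C_\varepsilon:=\{x\in\R^d\mid x_i+\varepsilon|x|\geq0\text{ for all }i\}.
\]
This is a rational simplicial cone. As $L\cap\N^d$ is finitely generated, there is $\delta>0$ in $\Gamma$ with $f(x)\geq|x|\delta$ on $L\cap\N^d$. Choose $c\in L$ with all coordinates at least $1$, and an integer $K\geq1$ with $f(c)<K\delta$. Put $\varepsilon:=1/K$. If $x\in L\cap C_\varepsilon$ and $m:=-\min_ix_i\geq1$, then $mK\leq|x|$ and $x+mc\in\N^d$. Therefore
\[
f(x)=f(x+mc)-mf(c)>(|x|-mK)\delta\geq0.
\]
Thus $f$ is strictly positive on $C_\varepsilon$.

\emph{Step 3: extensions of index two.} Let $L'\subseteq\Q^d$ be a lattice, let $f\colon L'\to\Gamma$ be strictly positive on $C_\varepsilon$, and let $w\notin L'$ with $2w\in L'$. By Dickson's lemma, there are finitely many $l_i\in L'$ such that
\[
(L'+w)\cap C_\varepsilon=\bigcup_i\big(l_i-w+(L'\cap C_\varepsilon)\big).
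\]
Put $b:=f(2w)$. We need $y\in\Gamma$ with $2y=b$ and $y<f(l_i)$ for all $i$. Since $l_i+l_j-2w$ is a nonzero element of $L'\cap C_\varepsilon$, we have $b-f(l_j)<f(l_i)$. Interpolating twice, we find $x$ and $z$ such that, for all $i,j$,
\[
b-f(l_j)<x<f(l_i)\qquad\text{and}\qquad x,\ b-x<z<f(l_i).
\]
Choose $a,a'>0$ with $2a=z-x$ and $2a'=z-(b-x)$. Then $y:=z-a-a'$ works. Setting $f(w):=y$ extends $f$ to $L'+\Z w$, strictly positively on $C_\varepsilon$. By iteration, we extend the original $f$ in this way to $L[\frac12]$.

\emph{Step 4: conclusion.} Let $V_0$ be a matrix of positive determinant whose columns are a basis of $L$. Consider the invertible real matrices $V$ whose columns lie in $\inter C_\varepsilon$ and whose inverse has strictly positive entries. They form an open set. It contains the positive multiples of $(1+\frac\varepsilon2J)^{-1}$, where all entries of $J$ are $1$, so it meets $V_0\,\mathrm{SL}_d(\R)$. Since $\mathrm{SL}_d(\R)$ is generated by elementary matrices, $\mathrm{SL}_d(\Z[\frac12])$ is dense in it. So the open set contains some $V_0g$ with $g\in\mathrm{SL}_d(\Z[\frac12])$.

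Choose $k$ such that $2^kg^{-1}$ is integral, and let $v_1,\dots,v_d$ be the columns of $2^{-k}V_0g$. Then $v_i\in L[\frac12]$, $f(v_i)>0$, and $L\subseteq\bigoplus_i\Z v_i$. For a suitable $m\geq1$, we have $\N^d\subseteq\sum_i\N\,v_i/m$. Choose $z_i>0$ with $mz_i=f(v_i)$. The morphism $v_i/m\mapsto z_i$ restricts to the desired extension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HB}]
Clearly (i) implies (ii). Assume (ii), and let $L_0:=\{n\in\Z^d\mid\sum_in_iy_i\in L\}$. The morphism
\[
h\colon L_0\to\Gamma,\qquad h(n):=\sum_in_ib_i-f\Big(\sum_in_iy_i\Big)
\]
is strictly positive on $\R^d_+$. Extend it to $\Z^d$ by Proposition~\ref{prop:lattice}. For $l\in L$ and $n\in\Z^d$, set
\[
F\Big(l+\sum_in_iy_i\Big):=f(l)+\sum_in_ib_i-h(n).
\]
This is well defined, extends $f$, and satisfies $F(y_i)<b_i$. Since $\Gamma$ is divisible, $F$ extends to $Y$.
\end{proof}

\section{A single source of perforation}

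We need a simple algebra with trivial $\K$-theory and a Cuntz class $x\neq\infty$ such that $2x=\infty$. Without the condition on $\K$-theory, such examples are due to R{\o}rdam \cite{R97}. We first give a version of his example with $\K_1=0$, and then remove $\K_0$ by means of a building block of Razak \cite{Ra02}.

\subsection{An AH algebra}

\begin{lma}\label{lma:AH}
There is a unital simple AH algebra $A_0$ of stable rank one, with $\K_1(A_0)=0$, such that:

(i) There are unital embeddings $M_{2^\infty}\to A_0$ and $A_0\to M_{2^\infty}$.

(ii) There are compact elements $\xi_1,\xi_2,\dots$ of $\Cu(A_0)$ with $[1]\leq2\xi_n$ and $[1]\not\leq\xi_1+\dots+\xi_n$ for all $n$.
\end{lma}

\begin{proof}
Put $d_1:=1$, $X_1:=S^2$ and
\[
d_{n+1}:=4^nd_n,\qquad X_{n+1}:=X_n^{4^n-1}\times(S^2)^{d_{n+1}}.
\]
Let $A_0$ be the limit of the algebras $M_{d_n}(C(X_n))$ along the diagonal maps given by the $4^n-1$ coordinate projections and one point evaluation. Choose the points so that, for every $m$, their images under the coordinate projections are dense in $X_m$. Then $A_0$ is simple, it has stable rank one by \cite{EHT09}, and $\K_1(A_0)=0$. The constant functions generate a unital copy of $M_{2^\infty}$. Any tracial state maps $\K_0(A_0)$ into $\Z[\frac12]$, so \ref{prg:finite} gives the other embedding.

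Let $\xi_n$ be the class of the sum of the pull-backs of the Hopf bundle from the last $d_n$ spheres in $X_n$. Twice the Hopf bundle has a nowhere vanishing section, so $[1]\leq2\xi_n$. At any stage $m\geq n$, the sum $\xi_1+\dots+\xi_n$ is represented by $\zeta\oplus\theta$, where $\zeta$ is a sum of Hopf bundles pulled back from distinct spheres, and $\theta$ is trivial of rank at most
\[
d_m\sum_{k\geq1}\sum_{i\geq k}4^{-i}<d_m.
\]
If $\zeta\oplus\theta$ contained a trivial bundle of rank $d_m$, the top Chern class of $\zeta$ would vanish. But that class is a product of generators of distinct spheres. By compactness of $[1]$, we get (ii).
\end{proof}

\subsection{Removing the \texorpdfstring{$\K$}{K}-theory}
Let
\[
R:=\{f\in C([0,1],M_2)\mid f(0)=\diag(a,0),\ f(1)=\diag(a,a)\text{ for some }a\in\C\},
\]
and write $\chi(f):=a$. The six-term sequence of $\chi$ gives $\K_*(R)=0$. We regard $R$ as a continuous field over $\R/\Z$, with fibre $\C$ at $0$ and $M_2$ elsewhere.

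For $0<c<1$, choose a path $(w_t)_{t\in[1-c,1]}$ of unitaries in $M_4$ from the transposition of the second and third coordinates to the identity. The formula
\[
\gamma_c(f)(t):=\begin{cases}f(t+c)\oplus0_2&\text{if }t\leq1-c,\\ w_t\big(f(t+c-1)\oplus f(t+c-1)\big)w_t^*&\text{if }t\geq1-c\end{cases}
\]
gives a continuous function with endpoints $f(c)\oplus0_2$ and $f(c)\oplus f(c)$. It therefore defines a $^*$-homomorphism $\gamma_c\colon R\to R\otimes M_2$. The fibre of $\gamma_c(f)$ at $t\in\R/\Z$ is a faithful image of the fibre of $f$ at $t+c$.

\begin{thm}\label{thm:A}
There is a separable, simple, nuclear, stably projectionless $C^*$-algebra $A$ of stable rank one, satisfying the UCT and with $\K_*(A)=0$, such that $\Gamma(A)$ contains an increasing sequence $(v_k)_k$ with the following properties:

(i) No $v_k$ belongs to $\Gamma^+$.

(ii) For every $b\in\Gamma(A)$, we have $b<2v_k$ and $b<3v_k$ for all large $k$.
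\end{thm}

\begin{proof}
The algebra $E:=R\otimes A_0$ has trivial $\K$-theory. It is a continuous field over the circle whose fibres are simple, of stable rank one and with trivial $\K_1$. Hence it has stable rank one, by \cite[Theorem 1.2]{ABPP14}. By Lemma~\ref{lma:AH}(i), there are embeddings $\kappa_n\colon A_0\to M_{2^\infty}\subseteq A_0$ such that $\kappa_n(1)$ has arbitrarily small trace. We fix these traces below. Put $m_1:=1$, $m_{n+1}:=(2n+1)m_n$, and let $A$ be the limit of the algebras $M_{m_n}(E)$ along the amplifications of
\[
\varphi_n:=\mathrm{id}_E\oplus\bigoplus_{i=1}^n\gamma_{i/(n+1)}\otimes\kappa_n\colon E\to M_{2n+1}(E).
\]
A nonzero element is nonzero over some arc, and so are all its later images. For large $n$, the translates of this arc by the multiples of $1/(n+1)$ cover the circle, so the image under $\varphi_n$ is full. Thus $A$ is simple. It is separable, nuclear, of stable rank one, satisfies the UCT and has trivial $\K$-theory. By cancellation of projections, it is stably projectionless.

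We now find $x\in\Cu(A)$ with $x\neq\infty=2x$. We identify the Cuntz semigroup of each stage with $\Cu(E)$, and write $\chi_*:=\Cu(\chi\otimes\mathrm{id})$. Let $h\in R$ be the strictly positive element $h(t):=\diag(1,t)$, and let $\omega:=[h\otimes1]$. The image $\omega_n$ at stage $n$ of the element $\omega$ of the first stage satisfies $\omega_n\leq m_n\omega$.

Split the sequence $(\xi_i)_i$ into consecutive blocks of lengths $m_1,m_2,\dots$, with sums $\eta_1,\eta_2,\dots$. Then $2\eta_n\geq m_n[1]$. Define an element $z_n$ at stage $n$ by
\[
z_1:=[h]\otimes\eta_1,\qquad z_{n+1}:=\Cu(\varphi_n)(z_n)+[h]\otimes\eta_{n+1}.
\]
By induction, $2z_n\geq n\omega_n$. So the supremum $x$ of the images of the $z_n$ in $\Cu(A)$ satisfies $2x=\infty$.

We have $z_n\leq l_n\omega$ for integers $l_n$ that do not depend on the $\kappa_i$. Hence
\[
\chi_*(z_{n+1})\leq\chi_*(z_n)+2nl_n[\kappa_n(1)]+\eta_{n+1}.
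\]
Choose $\kappa_n(1)$ of trace at most $2^{-n}/(2nl_n)$. Then $\chi_*(z_n)\leq\eta_1+\dots+\eta_n+[1]$ for all $n$.

Suppose that $x=\infty$, and let $\omega':=[(h-\frac12)_+\otimes1]\ll\omega$, at the first stage. By continuity of $\Cu$, the image of $2\omega'$ at some stage $n$ is dominated by $z_n$. This image dominates $2\omega'$, and $\chi_*(\omega')=[1]$. So $2[1]\leq\eta_1+\dots+\eta_n+[1]$. Cancelling $[1]$ contradicts Lemma~\ref{lma:AH}(ii). Thus $x\neq\infty$.

By Proposition~\ref{prop:cont}(i), there is $t\in\Gamma^+$ with $t\not\leq x$, and $x$ is the supremum of a $\ll$-increasing sequence $(x_k)_k$ in $\Gamma^+$. Put $v_k:=x_k-t$. Then (i) holds. For (ii) we may assume $b>0$. Since $b+3t\ll\infty=\sup_k2x_k$, we have $b+3t<2x_k$ for large $k$, and both inequalities follow.
\end{proof}

\section{Realizing an Elliott invariant}

We fix data as in Theorem~\ref{thm:main}, and $A$, $\Gamma=\Gamma(A)$ and $(v_k)_k$ as in Theorem~\ref{thm:A}. Enumerate $G^+\setminus\{0\}$ as $p_1,p_2,\dots$. For $n\geq0$, let $G_n$ be the subgroup generated by $u,p_1,\dots,p_n$, so that $G=\bigcup_nG_n$. Put $\varepsilon_n:=2^{-n-1}$.

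\subsection{Polytopes of functionals}
Let $\mathbb{A}_n:=\{s\in\Hom(G_n,\R)\mid s(u)=1\}$, and let $K_n\subseteq\mathbb{A}_n$ be the compact convex set of restrictions of states of $G$. Interiors are taken in $\mathbb{A}_n$. We choose rational polytopes $P_n\subseteq\mathbb{A}_n$ such that:

(P1) $K_n\subseteq\inter P_n$.

(P2) $s(p_i)>0$ for all $s\in P_n$ and $i\leq n$.

(P3) $s|_{G_n}\in(1-\varepsilon_n)K_n+\varepsilon_n\inter P_n$ for all $s\in P_{n+1}$.

\noindent This can be done inductively, since (P2) and (P3) only ask each polytope to lie in some open neighbourhood of the corresponding set $K_n$. Let $W_n$ be the set of vertices of $P_n$, and put
\[
M_n:=\{g\in G_n\mid w(g)\geq0\text{ for all }w\in W_{n+1}\},\qquad\Lambda_n:=M_n\setminus G^+.
\]

\begin{lma}\label{lma:holes}
The monoid $M_n$ is generated by the (finite) torsion subgroup of $G_n$ and finitely many elements at which all states of $G$ are strictly positive. The set $\Lambda_n$ is finite.
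\end{lma}

\begin{proof}
By Gordan's lemma, $M_n$ is generated by the torsion subgroup and by elements $g_1,\dots,g_l$ of infinite order. Each $g_i$ defines a nonzero affine function on $\mathbb{A}_{n+1}$ that is nonnegative on $P_{n+1}$, hence strictly positive on $K_{n+1}$. So there is $N\geq1$ such that $Ng_i>0$ for all $i$. Every element of $M_n$ has the form $g+\sum_ik_iNg_i$, with $k_i\in\N$ and $g$ in a fixed finite set. As the $Ng_i$ are order units, this element is in $G^+$ as soon as some $k_i$ is large.
\end{proof}

\subsection{Copying the order into \texorpdfstring{$\Gamma$}{Gamma}}
Fix integers $d_n\geq1$ with $d_nw(G_n)\subseteq\Z$ for all $w\in W_{n+1}$. In the next proposition, (i) and (ii) will determine the order of $\K_0(B)$, while (iii) will provide the connecting maps and (iv) will control the traces.

\begin{prop}\label{prop:beta}
There are group morphisms $\beta_n\colon G_n\to\Gamma$ such that, for all $n\geq0$:

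(i) $\beta_n(u)>0$, and $\beta_n(p_i)>0$ for $i\leq n$.

(ii) There is $k$ with $\beta_n(\lambda)<v_k$ for all $\lambda\in\Lambda_n$.

(iii) There are elements $z_w>0$ of $\Gamma$, for $w\in W_{n+1}$, with
\[
\beta_{n+1}(g)=\beta_n(g)+\sum_{w\in W_{n+1}}d_nw(g)\,z_w\qquad(g\in G_n).
\]

(iv) $N\beta_{n+1}(u)>2^{n+1}N\beta_n(u)$ for some $N\geq1$.
\end{prop}

\begin{proof}
As $G_0=\Z u$ and $\Lambda_0=\emptyset$, any choice of $\beta_0(u)>0$ will do. Suppose that $\beta_n$ satisfies (i) and (ii). Fix a state $s$ of $G$ and an integer $N\geq1$ with $s(\lambda)<N$ for all $\lambda\in\Lambda_{n+1}$. Put $b:=2^{n+1}N\beta_n(u)$.

By Lemma~\ref{lma:holes}, there is a constant $K$ such that any $g\in M_n$ with $s(g)\leq mN$ is the sum of a torsion element and at most $Km$ of the generators $g_i$. Since $\Gamma$ is directed, there is $b'\in\Gamma$ such that
\begin{equation}\label{eq:linear}
\beta_n(g)+mb\leq mb'\qquad\text{whenever }m\geq1,\ g\in M_n\text{ and }s(g)\leq mN.
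\end{equation}
Choose $v:=v_k$ with $k$ so large that $2b'<2v$, $3b'<3v$, and $\beta_n(\lambda)<v$ for all $\lambda\in\Lambda_n$. Then $mb'<mv$ for all $m\geq2$.

Let $Y:=G_{n+1}\oplus\Z^{W_{n+1}}$, and let $(\mathbf{e}_w)_w$ be the basis of the second summand. Write $\rho(g):=\sum_wd_nw(g)\mathbf{e}_w$ for $g\in G_n$. On the subgroup $L:=\{(g,-\rho(g))\mid g\in G_n\}$, define $f(g,-\rho(g)):=\beta_n(g)$. We look for an extension $F\colon Y\to\Gamma$ of $f$ such that
\[
F(\lambda,0)<v,\qquad F(-p_i,0)<0,\qquad F(-Nu,0)<-b,\qquad F(0,-\mathbf{e}_w)<0
\]
for $\lambda\in\Lambda_{n+1}$, $i\leq n+1$ and $w\in W_{n+1}$. Given such an $F$, the morphism $\beta_{n+1}(g):=F(g,0)$ and the elements $z_w:=F(0,\mathbf{e}_w)$ have all the required properties.

We check condition (ii) of Theorem~\ref{thm:HB}. A combination of the above elements of $Y$, with coefficients in $\N$ not all zero, has the form $(g,-a)$, where $a\in\N^{W_{n+1}}$ and
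\[
g=\lambda_1+\dots+\lambda_m-p-cNu.
\]
Here $m,c\in\N$, $\lambda_j\in\Lambda_{n+1}$, and $p$ is a possibly empty sum of the $p_i$. Suppose that $(g,-a)\in L$. Then $g\in G_n$ and $\rho(g)=a$, so $g\in M_n$ and $s(g)\geq0$. We must show that
\[
\beta_n(g)<mv-cb.
\]
If $m=0$, then $s(g)\geq0$ forces $c=0$ and $p$ to be the empty sum. So $a=0$, and all coefficients vanish, which is excluded. Hence $m\geq1$, and $s(g)\geq0$ gives $c<m$.

If $m=1$, then $c=0$ and $g=\lambda_1-p$. Since $\lambda_1\notin G^+$, we have $g\notin G^+$. Thus $g\in\Lambda_n$, and $\beta_n(g)<v$.

If $m\geq2$, then \eqref{eq:linear} gives $\beta_n(g)+cb\leq mb'<mv$.
\end{proof}

\subsection{The inductive system}
Let $\Sigma_n$ be the simplex of probability measures on $W_n$, and let $T_n$ be the direct convex sum of $\Delta$ and $\Sigma_n$. Let $r_n\colon T_n\to P_n$ be the continuous affine map given by $\delta\mapsto r(\delta)|_{G_n}$ on $\Delta$, and by the barycentre on $\Sigma_n$. By \ref{prg:range}, there is a classifiable algebra $C_n$ with
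\[
(\K_0(C_n),[1])=(G_n,u),\qquad\K_1(C_n)=G',\qquad T(C_n)=T_n,
\]
and with pairing $r_n$.

We shall construct Hilbert $A$-modules $H_n$ of class $\beta_n(u)$, and unital embeddings $\psi_n\colon C_n\to\cQ(H_n)$ with $\K_0(\psi_n)=\beta_n$. For $n=0$, they exist by the UCT, \ref{prg:infinite} and Proposition~\ref{prop:corona}. Given $H_n$ and $\psi_n$, put $D_n:=\pi^{-1}(\psi_n(C_n))\subseteq\cL(H_n)$, so that we have an essential extension
\[
0\longrightarrow\cK(H_n)\longrightarrow D_n\overset{q_n}\longrightarrow C_n\longrightarrow0.
\]
Since $\K_*(\cK(H_n))=0$, the map $q_n$ identifies $\K_0(D_n)$ with $G_n$ and $\K_1(D_n)$ with $G'$.

\begin{lma}\label{lma:D}
The algebra $D_n$ is separable, nuclear, of stable rank one, satisfies the UCT and has a faithful tracial state. Moreover,
\[
\{p_1,\dots,p_n\}\subseteq\K_0(D_n)^+\subseteq G^+.
\]
\end{lma}

\begin{proof}
Separability, nuclearity and the UCT pass to extensions. So does stable rank one when the index map vanishes; see \cite[Proposition 4]{LR95}. Being simple, nuclear and stably projectionless, $A$ has a nonzero densely defined lower semicontinuous trace; see \cite{BC82} and \cite{BK04}. Since $[H_n]\ll\infty$, this trace is bounded on $\cK(H_n)$. Its canonical extension to $D_n$ is faithful, as $\cK(H_n)$ is a simple essential ideal.

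Let $g\in G_n$ be the class of a projection $P\in M_k(D_n)$. Evaluating the traces of $C_n$ shows that $g$ is nonnegative on $P_n$, so $g\in M_n$ by (P3). Also, $\beta_n(g)=[PH_n^k]\in\Gamma^+$. As no $v_k$ is positive, Proposition~\ref{prop:beta}(ii) shows that $g\notin\Lambda_n$. Thus $g\in G^+$.

Now let $i\leq n$. By (P2), $p_i$ is the class of a projection $e\in M_k(C_n)$. By Proposition~\ref{prop:beta}(i), $\beta_n(p_i)$ is the class of a projection $P\in M_k(\cL(H_n))$, for $k$ large. Enlarging $k$, we may assume that $\psi_n(e)$ and $\pi(P)$ differ from $0$ and $1$. They have the same $\K_0$-class in the simple purely infinite algebra $M_k(\cQ(H_n))$, so they are unitarily equivalent \cite{Cu81}. After multiplying by a unitary coming from the corner of $\pi(P)$, we may assume that the implementing unitary is homotopic to $1$. It then lifts to a unitary $U$, and $UPU^*$ is a projection in $M_k(D_n)$ of class $p_i$.
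\end{proof}

\begin{lma}\label{lma:sigma}
There are continuous affine maps $a_n\colon T_{n+1}\to\Delta$ and $\sigma_n\colon T_{n+1}\to T(D_n)$ such that $a_n$ is the identity on $\Delta$ and, for every $t\in T_{n+1}$, the trace $\sigma_n(t)$ is faithful, induces $r_{n+1}(t)|_{G_n}$ on $\K_0(D_n)$, and satisfies
\[
\|\sigma_n(t)-a_n(t)\circ q_n\|\leq2\varepsilon_n.
\]
\end{lma}

\begin{proof}
We first define continuous affine maps $a_n\colon T_{n+1}\to\Delta$ and $s\colon T_{n+1}\to\inter P_n$ with
\[
r_{n+1}(t)|_{G_n}=(1-\varepsilon_n)\,r_n(a_n(t))+\varepsilon_ns(t).
\]
On $\Delta$, take $a_n:=\mathrm{id}$ and $s:=r_n$. At the vertices of $\Sigma_{n+1}$, use (P3) and the surjectivity of $r$.

Let $\tau_0$ be a faithful tracial state of $D_n$, inducing $s_0\in\mathbb{A}_n$. Since $s$ has compact image, for small $\eta>0$ we have $s=(1-\eta)s'+\eta s_0$, where $s'\colon T_{n+1}\to P_n$ is continuous and affine. The affine surjection of polytopes $\Sigma_n\to P_n$ is open. By Lazar's selection theorem \cite{La68}, $s'$ lifts to a continuous affine map $b\colon T_{n+1}\to\Sigma_n$. Put
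\[
\sigma_n(t):=\big((1-\varepsilon_n)a_n(t)+\varepsilon_n(1-\eta)b(t)\big)\circ q_n+\varepsilon_n\eta\,\tau_0.\qedhere
\]
\end{proof}

\begin{prg}\textbf{(The inductive step.)}
By \ref{prg:finite}, there is a unital embedding $j_n\colon D_n\to C_{n+1}$ that induces the inclusion $G_n\subseteq G_{n+1}$, the identity of $G'$, and $\sigma_n$.

Let $\cU$ be the universal UHF algebra and let $w\in W_{n+1}$, regarded as a vertex of $\Sigma_{n+1}$. The trace $\sigma_n(w)$ takes rational values on $G_n$. By \ref{prg:finite}, it is induced by a unital embedding $D_n\to\cU$. Let $Z'_w$ be a Hilbert $A$-module of class $z_w$. By Proposition~\ref{prop:cont}(v) and (C4), it is a sum of two isomorphic modules, each of which is a sum of three isomorphic modules, and so on. This gives a unital embedding $\cU\to\cL(Z_w')$. Put $Z_w:=(Z_w')^{d_n}$, and let $\theta_w$ be the composition
\[
D_n\longrightarrow\cU\simeq M_{d_n}(\cU)\longrightarrow\cL(Z_w).
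\]
Then $\K_0(\theta_w)(g)=d_nw(g)z_w$. Moreover, $\pi\circ\theta_w$ is injective, because $\cU$ is simple.

Let $H_{n+1}:=H_n\oplus\bigoplus_wZ_w$, and define
\[
\Phi_n\colon D_n\to\cL(H_{n+1}),\qquad\Phi_n(x):=x\oplus\bigoplus_w\theta_w(x).
\]
By Proposition~\ref{prop:beta}(iii), $[H_{n+1}]=\beta_{n+1}(u)$, and the unital embedding $\pi\circ\Phi_n$ induces $\beta_{n+1}|_{G_n}$. Lemma~\ref{lma:extend} gives a unital embedding $\psi_{n+1}\colon C_{n+1}\to\cQ(H_{n+1})$ with $\K_0(\psi_{n+1})=\beta_{n+1}$ and $\psi_{n+1}\circ j_n=\pi\circ\Phi_n$. This completes the construction, and we have
\[
\Phi_n(D_n)\subseteq D_{n+1},\qquad q_{n+1}\circ\Phi_n=j_n.
\]
\end{prg}

\begin{lma}\label{lma:traces}
For every $\tau\in T(D_{n+1})$, there is $\delta\in\Delta$ with $\|\tau\circ\Phi_n-\delta\circ q_n\|\leq4\varepsilon_n$.
\end{lma}

\begin{proof}
Every tracial state of $D_{n+1}$ is a convex combination of one that factors through $q_{n+1}$ and one that extends canonically from $\cK(H_{n+1})$. By convexity, it suffices to treat these two cases. The first follows from Lemma~\ref{lma:sigma}.

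In the second case, $\tau$ extends to a tracial state of $\cL(H_{n+1})$, and so defines a state of $\Gamma$ normalized at $\beta_{n+1}(u)$. By Proposition~\ref{prop:beta}(iv), the projection onto $H_n$ has trace $c\leq\varepsilon_n$. Since $\cU$ has a unique tracial state, we get $\tau\circ\Phi_n=c\tau'+(1-c)\sigma_n(t)$ for some $\tau'\in T(D_n)$ and $t\in\Sigma_{n+1}$. Take $\delta:=a_n(t)$.
\end{proof}

\subsection{The limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B:=\varinjlim(D_n,\Phi_n)$, and regard each $D_n$ as a subalgebra of $B$. By Lemma~\ref{lma:D}, $B$ is unital, separable, nuclear, of stable rank one and satisfies the UCT. The same lemma gives
\[
(\K_0(B),\K_0(B)^+,[1_B],\K_1(B))=(G,G^+,u,G').
\]

Let $0\neq x\in D_n$. The ideal of $D_{n+1}$ generated by $x$ contains the simple essential ideal $\cK(H_{n+1})$. It also maps onto the simple algebra $C_{n+1}$, since $j_n(x)\neq0$. So $x$ is full in $D_{n+1}$, and $B$ is simple.

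It remains to compute the traces. For $\delta\in\Delta$, the restriction of $\delta\circ q_{m+1}$ to $D_m$ is $\sigma_m(\delta)$, which is within $2\varepsilon_m$ of $\delta\circ q_m$. Hence the traces $\delta\circ q_m$ converge in norm on each $D_n$, uniformly in $\delta$. Their limit defines $\tau_\delta\in T(B)$, with
\begin{equation}\label{eq:trace}
\|\tau_\delta|_{D_n}-\delta\circ q_n\|\leq4\varepsilon_n.
\end{equation}
The map $\delta\mapsto\tau_\delta$ is continuous and affine, and $\tau_\delta$ induces $r(\delta)$ on $G$.

Let $\tau\in T(B)$. By Lemma~\ref{lma:traces} and \eqref{eq:trace}, for each $n$ some $\tau_\delta$ is within $8\varepsilon_n$ of $\tau$ on $D_n$. So the image of our map is dense. Being compact, it is all of $T(B)$.

Finally, suppose that $\tau_\delta=\tau_{\delta'}$, and let $f\in\Aff(\Delta)$ have norm at most $1$. Extend $f$ to $T_n$ by $0$ on $\Sigma_n$. It is then represented by a self-adjoint element of $C_n$ of norm at most $2$, which lifts to $D_n$ with the same norm. By \eqref{eq:trace}, $|f(\delta)-f(\delta')|\leq16\varepsilon_n$ for every $n$. Thus $\delta=\delta'$.
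\end{proof}

\section{Relation with the unitary Cuntz semigroup}

Let $B$ be a unital, simple, separable $C^*$-algebra of stable rank one. By \cite[Sections 3 and 4]{C21}, $\Cu_1(B)$ consists of $0$ and the pairs $(x,k)$ with $0\neq x\in\Cu(B)$ and $k\in\K_1(B)$. Such a pair is compact exactly when $x$ is. For a simple ordered group $G\neq0$ and an abelian group $G'$, put
\[
M(G,G'):=\{(0,0)\}\cup\big((G^+\setminus\{0\})\times G'\big),
\]
where $(g,k)\leq(h,l)$ if $g\leq h$ and $k=l$. The ordered monoid $\Cu_1(B)_c$ of compact elements is then $M(\K_0(B),\K_1(B))$.

\begin{cor}
For an ordered monoid $M$, the following are equivalent:

(i) $M\simeq\Cu_1(B)_c$ for a unital, simple, separable $C^*$-algebra $B$ of stable rank one.

(ii) The same holds with $B$ nuclear and satisfying the UCT.

(iii) $M\simeq M(G,G')$ for a countable simple ordered group $G\neq0$ and a countable abelian group $G'$.
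\end{cor}

\begin{proof}
Only the implication from (iii) to (ii) needs an argument. Fix $u>0$ in $G$. Apply Theorem~\ref{thm:main}, taking for $\Delta$ the probability measures on the state space of $G$, and for $r$ the barycentre map.
\end{proof}

The case $G=\Z$ completes the line of examples in \cite{EV00} and \cite{T03}.

\begin{cor}
Let $S$ be any submonoid of $\N$ with finite complement, and let $0\neq u\in S$. There is a unital, simple, separable, nuclear $C^*$-algebra $B$ of stable rank one, with a unique tracial state and trivial $\K_1$-group, such that $(\K_0(B),\K_0(B)^+,[1_B])\simeq(\Z,S,u)$.
\end{cor}

\begin{proof}
The ordered group $(\Z,S,u)$ is simple and has a unique state. Apply Theorem~\ref{thm:main} with $G'=0$ and $\Delta$ a point.
\end{proof}

\end{document}
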